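\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\B{{\mathcal B}}
\newcommand\En{{\mathcal E}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical NLW without finite energy]{Spacetime bounds for the energy-critical nonlinear wave equation without finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71, 35B40}

\begin{abstract}
The defocusing quintic wave equation in $\R^{1+3}$ is known to be globally wellposed for data of finite energy, with a spacetime bound depending on the energy. We show that the energy need not be finite. For $2\le q<4$, every datum in the critical Besov space $\dot B^1_{2,q}\times\dot B^0_{2,q}$ launches a global solution which scatters and obeys
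$$\|u\|_{L^4_tL^{12}_x(\R^{1+3})}\le M_q\big(\|(u,\partial_tu)(0)\|_{\dot B^1_{2,q}\times\dot B^0_{2,q}}\big).$$
No smallness or symmetry is assumed. For $q>4$ the left-hand side can be infinite even for small data. The proof does not use induction on energy. It rests on a quantitative statement about light cones: among $E^{2+\eps}$ consecutive scales, a solution of energy $E$ is almost linear on at least one.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing energy-critical wave equation
\begin{equation}\label{nlw}
\partial_{tt}u-\Delta u+u^5=0,\qquad (u,\partial_tu)(0)=\varphi=(\varphi_0,\varphi_1),
\end{equation}
for a real scalar field $u$ on $\R\times\R^3$. The conserved energy
$$\En(u)=\int_{\R^3}\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac16u^6\,dx$$
is invariant under the scaling $u(t,x)\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ of the equation. Global existence for finite energy data goes back to Struwe \cite{struwe}, Grillakis \cite{grillakis}, Kapitanski \cite{kap} and Shatah--Struwe \cite{ss}. Scattering, and a bound on the $L^4_tL^{12}_x$ norm by a function of the energy, are due to Bahouri--Shatah \cite{bs}, Bahouri--G\'erard \cite{bg} and Nakanishi \cite{nak}. Tao \cite{tao} made that function explicit: one can take $C(1+E)^{CE^{105/2}}$ for solutions of energy at most $E$.

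The local theory does not need the energy. Let $c_j=c_j(\varphi)$ be the $\dot H^1\times L^2$ norm of the part of $\varphi$ with frequencies $2^j\le|\xi|<2^{j+1}$, and put
$$\|\varphi\|_{\B_q}:=\Big(\sum_{j\in\Z}c_j^q\Big)^{1/q},\qquad \B_q=\dot B^1_{2,q}\times\dot B^0_{2,q}.$$
These spaces are all critical, they increase with $q$, and $\B_2$ is the energy space. Planchon \cite{planchon} solved \eqref{nlw} globally for small data in $\B_\infty$. Germain \cite{germain} interpolated between that result and the finite energy theory, and obtained large solutions of infinite energy. In three dimensions these are perturbations of finite energy solutions, and the permitted size of the perturbation depends on the energy. For $q>2$ no conservation law is available in $\B_q$, and to our knowledge it has remained open, for every $q>2$, whether all large data in $\B_q$ give global solutions. Our main result answers this for $q<4$.

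\begin{theorem}\label{main}
Let $2\le q<4$ and $\varphi\in\B_q$. Then \eqref{nlw} has a unique global solution $u\in L^5_tL^{10}_x(\R\times\R^3)$, and $(u,\partial_tu)\in C^0_t\B_q$. There is a nondecreasing function $M_q:[0,\infty)\to[0,\infty)$ such that
\begin{equation}\label{mainbound}
\|u\|_{L^4_tL^{12}_x(\R\times\R^3)}+\|u\|_{L^5_tL^{10}_x(\R\times\R^3)}\le M_q(\|\varphi\|_{\B_q}).
\end{equation}
Moreover there are free waves $u_\pm$ with data in $\B_q$ such that $\|\nabla_{t,x}(u-u_\pm)(t)\|_{L^2_x}\to0$ as $t\to\pm\infty$.
\end{theorem}

Thus the spacetime norm stays bounded along families of solutions whose energy tends to infinity, provided that the energy is spread over many scales. We deduce Theorem \ref{main} from a result in which even the boundedness of the $c_j$ is not assumed.

\begin{theorem}\label{general}
Suppose that $\varphi_0\in L^6(\R^3)$, that the free wave $z$ with data $\varphi$ lies in $L^5_tL^{10}_x(\R\times\R^3)$, and that for some $\theta<1/2$
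\begin{equation}\label{loggrowth}
\sum_{|j|\le J}c_j^2=O(J^\theta)\qquad\hbox{as }J\to\infty.
\end{equation}
Then \eqref{nlw} has a unique global solution $u\in L^5_tL^{10}_x(\R\times\R^3)$.
\end{theorem}

\begin{remark}
Apart from the endpoint $q=4$, Theorem \ref{main} covers every $q\geq 2$ for which the $L^4_tL^{12}_x$ norm can be expected to be finite. Indeed, fix a nonzero free wave with frequencies in a compact annulus, and add up widely separated translated and rescaled copies of it with coefficients $\gamma l^{-1/4}$, $l\ge1$. The sum $z$ is not in $L^4_tL^{12}_x$. For small $\gamma$ it is small in $\B_q$ for any given $q>4$, and small in $L^5_tL^{10}_x$ by Lemma \ref{besov}. The corresponding solution has $u-z\in L^4_tL^{12}_x$, so $u\notin L^4_tL^{12}_x$.
\end{remark}

\begin{remark}
We do not know whether global existence holds for $4\le q<\infty$. The passage from Theorem \ref{general} to the uniform bound \eqref{mainbound} uses compactness, so the function $M_q$ is not explicit. In particular we make no progress on the polynomial bound tentatively conjectured in \cite{tao}.
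\end{remark}

To see the difficulty, take $c_j=(1+|j|)^{-1/3}$. The frequencies $2^{-J}\le|\xi|\le2^J$ carry energy $E\sim J^{1/3}$, and the rest of the data is small only by a power of $E$. The standard stability lemma loses an exponential of the spacetime norm, so it cannot absorb such an error, even if the spacetime norm were known to be polynomial in $E$.

Instead we remove from $u$ the free evolution of the very high and very low frequencies, and estimate the energy of what remains. This is in the spirit of the frequency splitting of Bourgain \cite{bourgain} and Gallagher--Planchon \cite{gp}, and of the energy estimates for random data in \cite{bt}, \cite{op}. The remainder $v$ solves a forced equation with energy about $E$, and the argument has three steps.

The first and main step is to find, in any light cone and among any $E^{2+\eps}$ consecutive layers of it, one layer on which $v$ is almost linear (Proposition \ref{quiet}). We use the dilation identity underlying \cite{struwe}, \cite{grillakis}, \cite{ss}, \cite{bs}, \cite{bg}, in a form that is linear in the flux. We also use Tao's observation \cite{tao} that the flux controls the long-range effect of the nonlinearity in $L^\infty$, so that a solution cannot sustain itself across a long quiet range of scales. Combining this with a Strichartz norm close to $L^2_tL^\infty_x$, we find that a potential energy of size $E^{-1-\eps}$ is already small enough. This is the source of the exponent $2+\eps$, and hence of the conditions $\theta<1/2$ and $q<4$.

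One quiet layer in each backward cone makes $v$ small on all cubes of a definite size. The second step converts this local information into a global one: $v$ is the sum of a bounded function and a function whose spacetime norm does not grow with $E$ (Lemma \ref{levels}). This closes the energy estimate without any use of Gronwall's inequality. In the third step, one quiet layer in a forward cone gives scattering. The finite energy theory is not used at any point.

\section{Notation}

We write $X\lesssim Y$ for $X\le CY$, with subscripts to record the dependence of $C$ on parameters. For a spacetime region $\Omega$ we put
$$\|f\|_{S(\Omega)}:=\|1_\Omega f\|_{L^5_tL^{10}_x},\qquad\hbox{so that}\qquad\|1_\Omega f^5\|_{L^1_tL^2_x}=\|f\|_{S(\Omega)}^5 .$$
An interval $I$ stands for the slab $I\times\R^3$, and $S=S(\R)$. We write $H=\dot H^1\times L^2$ and $w[t]=(w(t),\partial_tw(t))$. A pair $(a,b)$ is \emph{admissible} if $2<a\le\infty$ and $\frac1a+\frac3b=\frac12$.

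Let $P_{\le j}$ be a smooth Fourier cutoff to $|\xi|\lesssim2^j$, and $P_j=P_{\le j}-P_{\le j-1}$. Put $\tilde c_j=\sum_{|i-j|\le2}c_i$. We only consider data for which $c_j$ grows at most polynomially in $|j|$. The $c_j$ are conserved by the free flow, and Bernstein's inequality gives
\begin{equation}\label{bernstein}
\|P_jz\|_{L^\infty_tL^2_x}\lesssim2^{-j}\tilde c_j,\qquad\|P_jz\|_{L^\infty_{t,x}}\lesssim2^{j/2}\tilde c_j .
\end{equation}
The free wave with data $\varphi$ is defined by the series $z=\sum_jP_jz$, which converges by \eqref{bernstein}.

We use three small absolute constants $1\gg\eta_0\gg\eta\gg\delta>0$, each chosen small depending on the previous ones.

\section{Fundamental solution, Strichartz, and Besov embeddings}

Let $DF$ be the solution of $(\partial_{tt}-\Delta)DF=F$ with zero data at $t=0$. For $t>0$,
\begin{equation}\label{kirchhoff}
DF(t,x)=\frac1{4\pi}\int_{|x'-x|<t}\frac{F(t-|x-x'|,x')}{|x-x'|}\,dx' .
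\end{equation}
In particular $D$ is a positive operator, and $DF(t,x)$ depends only on the values of $F$ on the backward light cone from $(t,x)$. For admissible $(a,b)$ and any $t_0\in I$ we have the Strichartz estimate \cite{gv}, \cite{kt}
\begin{equation}\label{strichartz}
\|w\|_{L^a_tL^b_x(I)}+\sup_{t\in I}\|w[t]\|_H\lesssim_a\|w[t_0]\|_H+\|(\partial_{tt}-\Delta)w\|_{L^1_tL^2_x(I)} .
\end{equation}
A \emph{solution} of \eqref{nlw} is a function which lies in $S(I)$ for compact subintervals $I$ of its lifespan and satisfies $u=z-D(u^5)$. The following facts are standard consequences of \eqref{strichartz}, by the contraction mapping principle and a continuity argument in time.

\begin{lemma}[Small data theory]\label{small}
\begin{itemize}
\item[(i)] Let $\Omega\subset\{t\ge0\}$ be measurable. If $v\in S(\Omega)$ satisfies $v=g-D(1_\Omega v^5)$ on $\Omega$, and $\|g\|_{S(\Omega)}\le\eta_0$, then $\|v\|_{S(\Omega)}\le2\|g\|_{S(\Omega)}$.
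\item[(ii)] If $z\in S$, then \eqref{nlw} has a unique maximal forward solution, on an interval $[0,T_+)$. If $T_+<\infty$ then $\|u\|_{S([0,T_+))}=\infty$.
\item[(iii)] If $\|z-D(1_{t<t_1}u^5)\|_{S([t_1,\infty))}\le\eta_0$ for some $0\le t_1<T_+$, then $T_+=\infty$ and $u\in S([0,\infty))$.
\end{itemize}
\end{lemma}

For free waves, the square sum over frequencies implicit in \eqref{strichartz} can be relaxed.

\begin{lemma}[Besov--Strichartz estimates]\label{besov}
Let $z$ be the free wave with data $\varphi$, and put $\alpha_j=2^{-j/2}\|P_jz\|_{L^\infty_{t,x}}\lesssim\tilde c_j$. Then
$$\|\varphi_0\|_{L^6}\lesssim\|\varphi\|_{\B_6},\qquad\|z\|_{L^4_tL^{12}_x}\lesssim\|\varphi\|_{\B_4},\qquad\|z\|_S^5\lesssim\sum_j\alpha_j\tilde c_j^4 .$$
\end{lemma}

\begin{proof}
For $1\le p<r<\infty$, Bernstein's inequality and real interpolation \cite{bl} give the embedding
$$\|f\|_{L^r}^r\lesssim_{p,r}\sum_j\big(2^{j(3/p-3/r)}\|P_jf\|_{L^p}\big)^r .$$
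The case $(p,r)=(2,6)$ is the first claim. The cases $(4,12)$ and $(5,10)$ give
$$\|z(t)\|_{L^{12}}^4\lesssim\sum_j2^{2j}\|P_jz(t)\|_{L^4}^4,\qquad\|z(t)\|_{L^{10}}^5\lesssim\sum_j2^{3j/2}\|P_jz(t)\|_{L^5}^5\le\sum_j\alpha_j2^{2j}\|P_jz(t)\|_{L^4}^4 .$$
Now integrate in $t$ and use Strichartz's inequality $\|P_jz\|_{L^4_{t,x}}\lesssim2^{-j/2}\tilde c_j$.
\end{proof}

\section{Energy bounds}\label{energysec}

Throughout this section we fix $0<\eps\le1$ and let $E$ be sufficiently large depending on $\eps$. We consider a function $v\in S([0,T])$, with $v[\cdot]\in C([0,T];H)$, such that
\begin{equation}\label{forced}
\partial_{tt}v-\Delta v+v^5=F,\qquad\sup_{0\le t\le T}\En(v[t])\le E,\qquad\|F\|_{L^1_tL^2_x([0,T])}\le1 .
\end{equation}
All source terms are extended by zero outside $[0,T]$. We write
\begin{equation}\label{pdef}
v=p-D(v^5),\qquad p:=y+DF,
\end{equation}
where $y$ is the free wave with data $v[0]$. By \eqref{strichartz}, all admissible norms of $p$, and $\sup_t\|p[t]\|_H$, are $O(E^{1/2})$.

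In energy identities we may argue as if $v$ were smooth and compactly supported in space. To justify this, approximate $v[0]$ in $H$ and $F-v^5$ in $L^1_tL^2_x$ by test functions, and solve the linear equation. The solutions converge to $v$ in $C^0_tH\cap S$, and they satisfy the equation in \eqref{forced} with forcing terms that converge to $F$ in $L^1_tL^2_x$.

Consider a forward or backward solid light cone, and choose coordinates in which it is $\Gamma=\{|x|<s\}$. Thus $s$ is the time measured from the vertex, which need not lie in $[0,T]$. Let $e(s)$ be the energy in $\{|x|<s\}$ at time $s$. For an interval $I=[s_-,s_+]$ of positive $s$ whose times lie in $[0,T]$, the flux is
\begin{align*}
\Phi(I)&:=e(s_+)-e(s_-)-\iint_{\Gamma\cap\{s\in I\}}F\,\partial_sv\\
&\phantom{:}=\int_I\int_{|x|=s}\frac12(\partial_sv+\partial_rv)^2+\frac12\big(|\nabla v|^2-|\partial_rv|^2\big)+\frac16v^6\,dS\,ds .
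\end{align*}
The first expression makes sense for all $v$ as in \eqref{forced}. The quantity
$$\mu(I):=\Phi(I)+E^{1/2}\|F\|_{L^1_tL^2_x(I)}$$
is nonnegative and additive in $I$, and $\mu(I)\lesssim E$.

In particular the integral of $v^6$ over the backward light cone from $(t,x)$ is $O(E)$. For rough $v$ this holds for almost every $(t,x)$, by Fatou's lemma. As in \cite{tao}, we insert this in \eqref{kirchhoff} and use H\"older's inequality. For any measurable $\Omega\subset[0,T]\times\R^3$ and almost every $(t,x)$ with $t>0$, we get
\begin{equation}\label{far}
D(1_\Omega|v|^5)(t,x)\lesssim E^{5/6}\Big(\int\frac{1_\Omega(t-|x-x'|,x')}{|x-x'|^6}\,dx'\Big)^{1/6}.
\end{equation}
Thus sources at least a time $r$ in the past contribute $O(E^{5/6}r^{-1/2})$.

Next we need the classical decay estimate for the potential energy. By using the flux on both sides of the given time, we make the estimate linear in the flux.

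\begin{lemma}[Morawetz-type inequality]\label{morawetz}
For $s_-\le s\le s_+$ we have
$$\int_{|x|<s}v^6(s,x)\,dx\lesssim\Big(\frac{s_-}s+\frac s{s_+}\Big)E+\mu([s_-,s_+]).$$
\end{lemma}

\begin{proof}
Write $\Phi=\Phi([s_-,s_+])$, $\psi(s,\omega)=v(s,s\omega)$ for $\omega\in S^2$, and $N(s)=\|\psi(s)\|_{L^2(S^2)}^2$. Then $\int_{s_-}^{s_+}s^2\|\partial_s\psi\|_{L^2(S^2)}^2\,ds\le2\Phi$. Put
$$V(s)=s\,e(s)+\int_{|x|<s}(x\cdot\nabla v+v)\,\partial_sv\,dx .$$
Multiplying the equation by $s\partial_sv+x\cdot\nabla v+v$ gives the dilation identity
$$V'(s)=s^3\|\partial_s\psi\|_{L^2(S^2)}^2+\frac{s^2}2N'(s)-\frac13\int_{|x|<s}v^6+\int_{|x|<s}F\,(s\partial_sv+x\cdot\nabla v+v).$$
We integrate from $s_-$ to $s$, and integrate the second term by parts. By Hardy's inequality, $|V(s_-)|\lesssim s_-E$ and the multiplier is $O(sE^{1/2})$ in $L^2(|x|<s)$. Hence
$$V(s)\le Cs_-E+2s\Phi+\frac{s^2}2N(s)+CsE^{1/2}\|F\|_{L^1_tL^2_x([s_-,s])}.$$
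On the other hand, $|x\cdot\nabla v+v|\le s\,|\nabla v+xv/|x|^2|$ in $\Gamma$, and
$$\int_{|x|<s}\Big|\nabla v+\frac{xv}{|x|^2}\Big|^2=\int_{|x|<s}|\nabla v|^2+sN(s).$$
So Cauchy--Schwarz gives $V(s)\ge\frac s6\int_{|x|<s}v^6-\frac{s^2}2N(s)$.

It remains to bound $sN(s)$. Integrating in the radial direction gives $s_+N(s_+)\le\|\nabla v(s_+)\|_{L^2}^2\le2E$. Integrating along the cone from $s$ to $s_+$ then gives
$$sN(s)\le2sN(s_+)+2s\Big(\int_s^{s_+}\|\partial_s\psi\|_{L^2(S^2)}\Big)^2\le\frac{4s}{s_+}E+4\Phi .\qedhere$$
\end{proof}

We now cut cones into layers. Put
\begin{equation}\label{Ln}
\Lambda:=E^4,\qquad n:=\lceil E^{2+\eps}\rceil ,
\end{equation}
and consider the following two configurations.

\begin{itemize}
\item[(B)] $\Gamma$ is the backward cone with vertex $(t_0,x_0)$. Here $s=t_0-t$ and $s_k=\tau_0\Lambda^{-k}$ for some $\tau_0>0$, and we assume $\tau_0\le t_0\le T+s_n$.
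\item[(F)] $\Gamma=\{|x|<t+\rho\}$ for some $\rho>0$. Here $s=t+\rho$ and $s_k=\rho\Lambda^k$, and we assume $T=s_n-\rho$ and $\|v\|_{S(\Gamma^c\cap[0,T])}\le1$.
\end{itemize}

In both cases the layer $K_k$, $0\le k<n$, is the part of $\Gamma$ with $s$ between $s_k$ and $s_{k+1}$. The layers lie in $[0,T]\times\R^3$ and are numbered in order of increasing time. For $1\le k\le n$ let $\Gamma_k$ be the part of $\Gamma\cap\{t\ge0\}$ which is earlier than $K_{k-1}$, and put
$$W_k:=D(1_{\Gamma_k}v^5).$$

\begin{lemma}[Distant layers are negligible]\label{memory}
Let $(a,b)$ be admissible with $a<\infty$. Then $\|W_k\|_{L^a_tL^b_x}\lesssim_aE^{-1}$ on the region $\Gamma\cap\{s\le s_k\}$ in case {\rm(B)}, and on the region $\{s\ge s_k\}$ in case {\rm(F)}.
\end{lemma}

\begin{proof}
In case (B) the sources are at least a time $s_{k-1}/2$ in the past, so \eqref{far} gives $|W_k|\lesssim E^{5/6}s_{k-1}^{-1/2}$. The function $1$ has norm $O(s_k^{1/2})$ on the region in question. So the norm of $W_k$ is $O(E^{5/6}\Lambda^{-1/2})$.

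In case (F) put $r=s_{k-1}$. The sources lie in $\{|x'|\le r\}$, at least a time $s/2$ in the past, so \eqref{far} gives $|W_k|\lesssim E^{5/6}r^{1/2}s^{-1}$. By \eqref{kirchhoff}, $W_k$ is supported in the shell $s-2r\le|x|\le s$, whose volume is $O(s^2r)$. Since $\frac1a+\frac2b-1=-\frac12-\frac1b$, the norm on $\{s\ge\Lambda r\}$ is $O_a(E^{5/6}\Lambda^{-1/2-1/b})$.
\end{proof}

The next proposition is the heart of the paper.

\begin{proposition}[Existence of a quiet layer]\label{quiet}
In either configuration there is $1\le k\le n-2$ with
$$\|v\|_{S(K_k)}^5\lesssim_\eps E^{-\eps/3}.$$
\end{proposition}

\begin{proof}
All implied constants in this proof may depend on $\eps$. Let $(a,b)$ be the admissible pair with $a=2+\eps/10$, let $X=L^a_tL^b_x$, and put
$$x_k:=\|v\|_{X(K_k)},\qquad\sigma_k:=\|v\|_{S(K_k)}^5 .$$

\emph{Step 1: choice of a block.} Let $m=\lceil2/\eps\rceil$. There are $\gtrsim n$ disjoint blocks of $m+3$ consecutive layers. Both $\mu$ and $\|p\|_X^a$ are additive over the layers, with totals $O(E)$ and $O(E^{a/2})$. By the pigeonhole principle there is a block $K_{l-1},\dots,K_{l+m+1}$ on which
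$$\mu\lesssim E^{-1-\eps},\qquad\|p\|_X\lesssim1 .$$
From now on $l\le k\le l+m$. We apply Lemma \ref{morawetz} on the union of $K_k$ and its two neighbours. It shows that $\int v^6\,dx\lesssim E^{-1-\eps}$ on every time slice of $K_k$.

On each slice, H\"older's inequality gives $\|v\|_{L^{10}}^5\le\|v\|_{L^6}^{5-a}\|v\|_{L^b}^a$. Moreover
$$-(1+\eps)\frac{5-a}6+\frac{a-1}2=-\frac{\eps(26-\eps)}{60}\le-\frac\eps3 .$$
So for every region $K\subset K_k$,
\begin{equation}\label{interp}
\|v\|_{S(K)}^5\lesssim E^{-\eps/3}\big(E^{-1/2}\|v\|_{X(K)}\big)^{a-1}\|v\|_{X(K)} .
\end{equation}

\emph{Step 2: a crude bound.} We apply Duhamel's formula from the initial time of $K_k$. The data at that time are $O(E^{1/2})$ in $H$, and $F$ contributes $O(1)$. The values of $v^5$ outside $\Gamma$ do not influence $\Gamma$ in case (B), and they contribute $O(1)$ in case (F). Hence \eqref{strichartz} gives
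$$\|v\|_{X(K)}\lesssim E^{1/2}+\|v\|_{S(K)}^5\qquad\hbox{for }K=K_k\cap\{t\le t'\}.$$
The left side is finite and continuous in $t'$. By \eqref{interp} and a continuity argument, $x_k\lesssim E^{1/2}$. Using \eqref{interp} once more,
\begin{equation}\label{sigma}
\sigma_k\lesssim E^{-\eps/3}x_k .
\end{equation}

\emph{Step 3: iteration.} Now we apply Duhamel's formula from time $0$. On $K_k$ we have
$$v=p-D(1_{\Gamma^c}v^5)-W_k-D(1_{K_{k-1}\cup K_k}v^5).$$
The first three terms are $O(1)$ in $X(K_k)$, by Step 1, the remark in Step 2 on the exterior of $\Gamma$, and Lemma \ref{memory}. So $x_k\lesssim1+\sigma_{k-1}+\sigma_k$. For $l<k\le l+m$ we insert \eqref{sigma} and absorb the last term, obtaining
$$x_k\lesssim1+E^{-\eps/3}x_{k-1}.$$
Since $x_l\lesssim E^{1/2}$ and $m\eps/3>1/2$, we conclude that $x_{l+m}\lesssim1$. The claim follows from \eqref{sigma} with $k=l+m$.
\end{proof}

Given $\tau>0$, we partition $[0,T]\times\R^3$ by the grid $\tau\Z^4$ into cubes $Q$; those in the last time slab may be truncated. We abbreviate $\|f\|_Q=\|f\|_{S(Q)}$.

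\begin{corollary}[Smallness on cubes]\label{cubes}
Suppose that $\|p\|_{S(I)}\le\eta$ for every interval $I\subset[0,T]$ of length at most $\tau_0$. Let $\tau=\frac12\tau_0\Lambda^{-n}$. Then $\|v\|_Q\le4\eta$ for every cube $Q$.
\end{corollary}

\begin{proof}
Let $t_Q$ be the final time of $Q$, let $x_0$ be its spatial centre, and put $t_0=t_Q+\tau$. If $t_0<\tau_0$, apply Lemma \ref{small}(i) on $[0,t_Q]\times\R^3$.

Otherwise we are in configuration (B), with $s_n=2\tau$, and $Q\subset\Gamma\cap\{s\le s_n\}$. Take $k$ from Proposition \ref{quiet}, and let $\Omega=\Gamma\cap\{s\le s_{k+1},\ t\le T\}$. On $\Omega$ we have
$$v=\big(p-W_{k+1}-D(1_{K_k}v^5)\big)-D(1_\Omega v^5).$$
The term in parentheses has $S(\Omega)$ norm at most $\eta+O_\eps(E^{-\eps/3})\le2\eta$. Now apply Lemma \ref{small}(i).
\end{proof}

Summing this bound over the cubes would lose an exponential of $E$. The next lemma shows that the entire loss can be placed in a bounded function.

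\begin{lemma}[Control of large values]\label{levels}
Let $\tau\le1$, and suppose that $\|v\|_Q,\|p\|_Q\le4\eta$ for every cube $Q$. Then there is $\lambda\ge1$ with
$$\log\lambda\lesssim\log E\cdot\log\frac{E(1+T)}\tau$$
such that $G:=|D(v^5)|$ obeys $\|(G-\lambda)_+\|_{S([0,T])}\lesssim1+\|p\|_{S([0,T])}^5$.
\end{lemma}

\begin{proof}
By Minkowski's inequality, $(\sum_Q\|f\|_Q^{10})^{1/10}\le\|f\|_{S(I)}$ when $Q$ ranges over the cubes in one time slab $I$. Consequently
\begin{equation}\label{amalgam}
\Big(\sum_Q\|f\|_Q^{25}\Big)^{1/25}\le\|f\|_{S([0,T])}\le\Big(\sum_Q\|f\|_Q^5\Big)^{1/5},
\end{equation}
the second inequality being immediate. We write $Q'\sim Q$ if the closures of the two cubes meet.

On one time slab $I$ we have $v=g-D(1_Iv^5)$ with $\|g\|_{S(I)}\lesssim E^{1/2}$. By finite speed of propagation,
$$\|v\|_Q\le\|g\|_Q+C\eta^4\sum_{Q'\sim Q,\ Q'\subset I}\|v\|_{Q'} .$$
We take the $\ell^{10}$ norm over the cubes of the slab, which is finite, and absorb the last term. This gives the bound $O(E^{1/2})$ for that norm. Summing over the slabs,
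\begin{equation}\label{crude}
\sum_Q\|v\|_Q^{25}\lesssim(1+T/\tau)E^{25/2}.
\end{equation}

Put $\lambda_j=E^{j+1}\tau^{-1/2}$, $G_j=(G-\lambda_j)_+$ and $\beta_j(Q)=\|G_j\|_Q$. By \eqref{pdef}, $\beta_j(Q)\le8\eta$. Let $D_r$ be the operator \eqref{kirchhoff} with the integral restricted to $|x-x'|<r$. It is positive, $D_r1\le r^2/2$, and by \eqref{far}
\begin{equation}\label{split}
G\le CE^{5/6}r^{-1/2}+D_r(|v|^5).
\end{equation}
If $r\le\tau$ and $f\ge0$, then on $Q$ the function $D_rf$ is at most $D$ applied to the restriction of $f$ to the cubes $Q'\sim Q$. So \eqref{strichartz} gives
\begin{equation}\label{localD}
\|D_r(|h|^5)\|_Q\lesssim\sum_{Q'\sim Q}\|h\|_{Q'}^5\qquad(r\le\tau).
\end{equation}
Taking $r=\tau$ in \eqref{split} gives $G_0\le D_\tau(|v|^5)$. By \eqref{localD} and \eqref{crude},
$$\|\beta_0\|_{\ell^5}\lesssim(1+T/\tau)E^{5/2}.$$

Next take $r=\lambda_j^{-2}\le\tau$ in \eqref{split}, and use $|v|\le|p|+\lambda_j+G_j$. This gives
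$$G\le(CE^{5/6}+41)\lambda_j+81D_r(|p|^5+G_j^5).$$
The first term is at most $\lambda_{j+1}$, so $G_{j+1}\le81D_r(|p|^5+G_j^5)$. By \eqref{localD} and \eqref{amalgam},
$$\|\beta_{j+1}\|_{\ell^5}\le C\|p\|_{S([0,T])}^5+C\eta^4\|\beta_j\|_{\ell^5}\le C\|p\|_{S([0,T])}^5+\tfrac12\|\beta_j\|_{\ell^5}.$$
After $j=O(\log(E(1+T)/\tau))$ steps we have $\|\beta_j\|_{\ell^5}\lesssim1+\|p\|_{S([0,T])}^5$. By \eqref{amalgam}, the claim holds with $\lambda=\lambda_j$.
\end{proof}

\section{Global existence and scattering}

We now prove Theorem \ref{general}. By time reversal it suffices to treat $t\ge0$. We may assume $\theta>0$, and we fix $0<\eps\le1$ with $\theta(2+\eps)<1$. Since $z\in S$, we can fix $0<\tau_0\le1\le\rho$ such that
\begin{equation}\label{zsmall}
\|z\|_{S(I)}\le\frac\eta2\quad\hbox{whenever }|I|\le\tau_0,\qquad\|z\|_{S(\{|x|\ge\rho\}\cup\{t\ge\rho\})}\le\frac\eta2 .
\end{equation}
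Let $J$ be a large integer. In this section implied constants may depend on $\varphi$ and $\eps$, and $o(1)$ refers to the limit $J\to\infty$. The constants written $C$ are absolute.

We split
$$z=y+\zeta,\qquad\zeta=\zeta_{\rm hi}+\zeta_{\rm lo},\qquad\zeta_{\rm hi}=(1-P_{\le J})z,\qquad\zeta_{\rm lo}=P_{\le-J}z .$$
By dominated convergence, \eqref{bernstein} and \eqref{loggrowth},
\begin{equation}\label{zeta}
\|\zeta\|_S=o(1),\qquad\|\zeta_{\rm hi}\|_{L^\infty_tL^2_x}+\|\zeta_{\rm lo}\|_{L^\infty_{t,x}}\lesssim2^{-J/3}.
\end{equation}
By \eqref{loggrowth} and $\varphi_0\in L^6$, we can choose $E\sim J^\theta$ with $\En(y[0])\le E/4$. Define $\Lambda$ and $n$ by \eqref{Ln}, and put
$$T:=\rho\Lambda^n-\rho,\qquad\tau:=\tfrac12\tau_0\Lambda^{-n}.$$
Then $\log(T/\tau)\lesssim E^{2+\eps}\log E$. By the choice of $\eps$,
\begin{equation}\label{room}
\log E\cdot\log\frac{E(1+T)}\tau=o(J).
\end{equation}

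Let $u$ be the maximal solution, on $[0,T_+)$. The function $v:=u-\zeta=y-D(u^5)$ has finite energy, and
$$\partial_{tt}v-\Delta v+v^5=F:=v^5-(v+\zeta)^5 .$$

\begin{proposition}[Bootstrap step]\label{boot}
Let $J$ be sufficiently large. Suppose that $T'\le T$, $T'<T_+$ and $\|F\|_{L^1_tL^2_x([0,T'])}\le\delta$. Then $\|F\|_{L^1_tL^2_x([0,T'])}\le\delta/2$, and $\|u\|_{S([0,T'])}$ is bounded independently of $T'$.
\end{proposition}

\begin{proof}
All norms are taken on $[0,T']$. The energy inequality gives $\En(v[t])^{1/2}\le\frac12E^{1/2}+\delta$, so \eqref{forced} holds on $[0,T']$. The function $p=z-\zeta+DF$ obeys
\begin{equation}\label{pz}
\|p-z\|_S\le o(1)+C\delta\le\eta/2 .
\end{equation}
By \eqref{zsmall}, Corollary \ref{cubes} applies, and hence so does Lemma \ref{levels}. By \eqref{room}, the resulting $\lambda$ satisfies $\log\lambda=o(J)$, uniformly in $T'$. We have
$$|v|\le v_\lambda+h,\qquad v_\lambda:=\min(|v|,\lambda),\qquad h:=|p|+(G-\lambda)_+ ,$$
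and $\|h\|_S\lesssim1$ with a constant independent of $J$.

Now $|F|\lesssim|\zeta|^5+h^4|\zeta|+v_\lambda^4|\zeta|$. We also have $\|v_\lambda^4\|_{L^2_x}\le\lambda\|v\|_{L^6_x}^3\lesssim\lambda E^{1/2}$. Therefore
$$\|F\|_{L^1_tL^2_x}\lesssim\|\zeta\|_S^5+\|\zeta\|_S+T\lambda^4\|\zeta_{\rm hi}\|_{L^\infty_tL^2_x}+T\lambda E^{1/2}\|\zeta_{\rm lo}\|_{L^\infty_{t,x}} .$$
Each of $T$, $\lambda$ and $E$ is $2^{o(J)}$, so the right side is $o(1)$ by \eqref{zeta}. This proves the first claim. The second follows from $|u|\le v_\lambda+h+|\zeta|$ and $\|v_\lambda\|_S^5\lesssim T\lambda^2E^{1/2}$.
\end{proof}

By a continuity argument and Lemma \ref{small}(ii), we conclude that $T_+>T$, that $\|F\|_{L^1_tL^2_x([0,T])}\le\delta$, and that \eqref{forced} and \eqref{pz} hold on $[0,T]$.

Let $\Gamma=\{|x|<t+\rho\}$. The exterior $\Gamma^c$ contains the backward light cone of each of its points, so $v=p-D(1_{\Gamma^c}v^5)$ there. By \eqref{zsmall}, \eqref{pz} and Lemma \ref{small}(i),
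$$\|v\|_{S(\Gamma^c\cap[0,T])}\le2\eta .$$
We are therefore in configuration (F). Take $k$ from Proposition \ref{quiet}, and let $t_1=s_{k+1}-\rho$ be the final time of $K_k$, so that $\rho\le t_1\le T$. Since $u^5=v^5-F$,
$$z-D(1_{t<t_1}u^5)=z+D(1_{t<t_1}F)-D(1_{\Gamma^c\cap\{t<t_1\}}v^5)-W_{k+1}-D(1_{K_k}v^5).$$
We estimate the five terms in $S([t_1,\infty))$. We use \eqref{zsmall} for the first, Lemma \ref{memory} for the fourth, and \eqref{strichartz} for the others. The total is at most
$$\frac\eta2+C\delta+C\eta^5+O(E^{-1})+O(E^{-\eps/3})\le\eta_0 .$$
By Lemma \ref{small}(iii), $T_+=\infty$ and $u\in S([0,\infty))$. This proves Theorem \ref{general}. \qed

\section{Proof of main theorem}

Let $2\le q<4$ and $\varphi\in\B_q$. By H\"older's inequality, \eqref{loggrowth} holds with $\theta=1-2/q<1/2$. By Lemma \ref{besov}, $\varphi_0\in L^6$ and $z\in S\cap L^4_tL^{12}_x$. So Theorem \ref{general} gives a unique global solution $u\in S$.

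Since $u^5\in L^1_tL^2_x$, the function $u-z=-D(u^5)$ lies in $C^0_tH$ and is asymptotic in $H$ to free waves of finite energy as $t\to\pm\infty$. Also $H\subset\B_q$, and the free flow is strongly continuous on $\B_q$. This gives the continuity and scattering claims. Finally $\|u\|_{L^4_tL^{12}_x}\lesssim\|\varphi\|_{\B_q}+\|u\|_S^5$.

It remains to show that $\|u\|_S$ is bounded on bounded subsets of $\B_q$. We follow the compactness method of Bahouri--G\'erard \cite{bg}; for profile decompositions in Besov spaces see also \cite{gkp}. We identify free waves with their data, so that they form the reflexive space $\B_q$. Let $\mathcal G$ be the group of maps
$$(gf)(t,x)=2^{k/2}f\big(2^k(t-t_0),2^k(x-x_0)\big),\qquad k\in\Z,\quad(t_0,x_0)\in\R^{1+3}.$$
It acts isometrically and strongly continuously on $\B_q$ and on $S$, and it preserves the equation. Write $g_\nu\to\infty$ if $g_\nu$ leaves every compact subset of $\mathcal G$. In that case
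\begin{equation}\label{orth}
g_\nu w\rightharpoonup0\quad(w\in\B_q),\qquad\big\|(g_\nu f)\,\tilde f^4\big\|_{L^1_tL^2_x}\to0\quad(f,\tilde f\in S).
\end{equation}
By density, it suffices to check the first claim when $w$ has smooth Fourier transform supported in an annulus, where it follows from the dispersive estimate. For the second it suffices to take $f,\tilde f\in C_c$.

\begin{lemma}[Profile decomposition]\label{profile}
Let $\|z_\nu\|_{\B_q}\le B$. Along a subsequence we can write, for each $L$,
$$z_\nu=\sum_{i=1}^Lg^i_\nu z^i+r^L_\nu ,$$
where $\sum_i\|z^i\|_{\B_q}^q\le B^q$, where $(g^i_\nu)^{-1}g^{i'}_\nu\to\infty$ for $i\ne i'$, and where
$$\lim_{L\to\infty}\limsup_{\nu\to\infty}\|r^L_\nu\|_S=0 .$$
\end{lemma}

\begin{proof}
Put $r^0_\nu=z_\nu$. Given $r^L_\nu$, let $d_L$ be the supremum of the norms of all weak limits of subsequences of $g_\nu^{-1}r^L_\nu$, with $g_\nu\in\mathcal G$ arbitrary. If $d_L=0$ we stop, and the sum is finite. Otherwise we pass to a subsequence with $(g^{L+1}_\nu)^{-1}r^L_\nu\rightharpoonup z^{L+1}$ and $\|z^{L+1}\|_{\B_q}\ge d_L/2$, and we put $r^{L+1}_\nu=r^L_\nu-g^{L+1}_\nu z^{L+1}$. At the end we take a diagonal subsequence.

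Suppose inductively that $(g^i_\nu)^{-1}r^L_\nu\rightharpoonup0$ for $i\le L$. Since $z^{L+1}\ne0$, this forces $(g^i_\nu)^{-1}g^{L+1}_\nu\to\infty$. By \eqref{orth}, the inductive hypothesis then holds for $L+1$.

If $w_\nu\rightharpoonup w$, then $c_j(w_\nu)^2=c_j(w)^2+c_j(w_\nu-w)^2+o(1)$ for each $j$. We use this for finitely many $j$, and the triangle inequality for the remaining $j$. Since $q\ge2$, we obtain
$$\|w_\nu\|_{\B_q}^q\ge\|w\|_{\B_q}^q+\|w_\nu-w\|_{\B_q}^q-o(1).$$
Hence $\sum_{i\le L}\|z^i\|_{\B_q}^q+\limsup_\nu\|r^L_\nu\|_{\B_q}^q\le B^q$, and so $d_L\to0$.

Every value of $2^{-j/2}P_jr^L_\nu$ has the form $P_0(g^{-1}r^L_\nu)(0,0)$, and $w\mapsto P_0w(0,0)$ is a bounded functional on $\B_q$. Thus Lemma \ref{besov} gives $\limsup_\nu\|r^L_\nu\|_S^5\lesssim d_LB^4$.
\end{proof}

Suppose for contradiction that $\|z_\nu\|_{\B_q}\le B$, while the corresponding solutions satisfy $\|u_\nu\|_S\to\infty$. Apply Lemma \ref{profile}. Let $t^i_\nu$ be the time at which $z^i$ is evaluated when $g^i_\nu z^i$ is evaluated at $t=0$. We may assume $t^i_\nu\to t^i\in[-\infty,\infty]$.

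Let $u^i$ be the solution with free part $z^i$ and with Duhamel integral based at $t^i$. If $t^i$ is infinite, $u^i$ is first constructed near $t^i$ by the contraction mapping principle. In all cases its data at a finite time lie in $\B_q$, so by the first part of this section $u^i$ is global and lies in $S$. For all but finitely many $i$, the small data theory gives $\|u^i\|_S\lesssim\|z^i\|_{\B_q}$. Therefore
$$A:=\Big(\sum_i\|u^i\|_S^5\Big)^{1/5}<\infty .$$
The functions $u^i_\nu=g^i_\nu u^i$ satisfy $u^i_\nu=g^i_\nu z^i-D((u^i_\nu)^5)+o(1)$ in $S$, because the norm of $u^i$ between the times $t^i_\nu$ and $t^i$ tends to zero. By \eqref{orth}, for each fixed $L$,
$$\Big\|\Big(\sum_{i\le L}u^i_\nu\Big)^5-\sum_{i\le L}(u^i_\nu)^5\Big\|_{L^1_tL^2_x}\to0,\qquad\hbox{and so}\qquad\limsup_\nu\Big\|\sum_{i\le L}u^i_\nu\Big\|_S\le A .$$
Put $U_\nu=\sum_{i\le L}u^i_\nu+r^L_\nu$. Given $\kappa>0$, we take $L$ large and then $\nu$ large. Then $\|U_\nu\|_S\le A+1$ and
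$$U_\nu=z_\nu-D(U_\nu^5)+e_\nu,\qquad\|e_\nu\|_S\le\kappa .$$
We split each half-line into $O_A(1)$ intervals on which $\|U_\nu\|_S\le\eta_0$, and apply \eqref{strichartz} to
$$u_\nu-U_\nu=-D(u_\nu^5-U_\nu^5)-e_\nu$$
on these intervals in turn. If $\kappa$ is small depending on $A$, this gives $\|u_\nu-U_\nu\|_S\lesssim_A\kappa$. So $\|u_\nu\|_S$ is bounded, which is a contradiction. This proves \eqref{mainbound} and completes the proof of Theorem \ref{main}. \qed

\end{document}
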